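\documentclass[12pt]{article}
\usepackage{amscd,amssymb,amsmath,amsthm}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newtheorem{Corollary}{Corollary}

\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Nat}{\mathsf{Nat}}
\newcommand{\rarr}{\rightarrow}
\newcommand{\bpf}{\noindent{\em Proof.} }
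\newcommand{\epf}{\qed\vspace{10pt}}

\begin{document}

\title{Degree 0 Donaldson-Thomas cycles in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}

Let $X$ be a nonsingular, projective 3-fold over a field $k$. The Hilbert
scheme of $n$ points of $X$ carries a virtual class of dimension 0.
For $k=\com$, the degrees of these classes are given by
\begin{equation}
\label{num}
\sum_{n\geq 0} \deg\, [\Hilb^n(X)]^{vir}\ q^n = M(-q)^{\int_X c_3(T_X\otimes K_X)},
\end{equation}
where $M(q)=\prod_{n\geq 1}(1-q^n)^{-n}$.
We answer two questions left open by the complex formula.

The first concerns the field. In characteristic $p$, a 3-fold need not lift
to characteristic 0, even if it is Calabi-Yau \cite{Serre,Hir}. Its invariants
then cannot be reached by specialization. We prove \eqref{num} over every field.

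The second concerns the virtual class itself. Already over $\com$, the Chow group of
0-cycles can be infinite dimensional, and the degree sees little of it.
We determine $[\Hilb^n(X)]^{vir}$ up to rational equivalence, with
$\Q$-coefficients.

Both results follow from a single identity, Theorem \ref{main}, in the Chow groups
of the symmetric products. The identity holds for every smooth family of
quasi-projective 3-folds over a smooth base. The main step is Theorem \ref{gen}, valid in all
dimensions: a coherent sheaf on $X^n$ which is functorial for \'etale maps of $X$
is assembled from tensor bundles on the diagonals.

\subsection{Earlier work}

Formula \eqref{num} was conjectured in \cite{MNOP1}. The equivariant series of $\com^3$, and
hence the toric case, was calculated in \cite{MNOP2}. We use the calculation for $\com^3$
in Section \ref{loc}.

Over $\com$, the formula was proven by Behrend and Fantechi for Calabi-Yau
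3-folds \cite{BF2}, and by J.~Li \cite{Li} and Levine and Pandharipande \cite{LP} in general.
The three proofs use microlocal geometry, the complex topology, and
resolution and factorization of birational maps respectively. Another complex approach, by
wall-crossing, is given in \cite{Nes}. Cobordism rings in positive
characteristic have very recently been studied, see \cite{Rep}, and the
method of \cite{LP} may now be adaptable to the numerical question. Our argument uses neither cobordism nor
a degeneration formula. We do not know an earlier statement of Theorem \ref{main},
even for $k=\com$.

Universality for Hilbert schemes of points goes back to
\cite{EGL} for surfaces. Ordering the points and comparing the
diagonals is the method of \cite{Li}, developed further by Rennemo \cite{Ren}.
The closest predecessor of Theorem \ref{gen} is Okounkov's d\'evissage of
factorizable sheaves on complex symmetric products \cite[Section 5.3]{Ok}.
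Our natural sheaves are algebraic analogues, in several variables, of the natural
bundles of differential geometry \cite{PT}.

\section{The virtual cycle}

\subsection{Families}

A {\em family} of relative dimension $d$ is a smooth morphism
$$X\rarr S$$
of pure relative dimension $d$ between smooth, quasi-projective $k$-schemes,
with $S$ equidimensional. The fibers may be disconnected. We write $X^n$
for the $n^{th}$ fiber power over $S$ and $T$ for the relative tangent bundle.
All Chow groups are taken with $\Q$-coefficients.

The relative Hilbert scheme and symmetric product are related by
$$\Hilb^n(X/S)\ \stackrel{h}{\longrightarrow}\ \Sym^n(X/S)\ \stackrel{\sigma}{\longleftarrow}\ X^n .$$
The Hilbert-Chow morphism $h$ exists in all characteristics \cite{Iv} and is projective.
The quotient map $\sigma$ is finite. Since $X$ is flat over $S$, the diagram commutes with base change.

\subsection{DT theory}
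\label{dt}

Let $d=3$. We recall the obstruction theory of \cite{Thom,HT} in a form
which requires neither properness nor characteristic 0.

Let $H=\Hilb^n(X/S)$, let $\pi:H\times_S X\rarr H$ be the projection, and let
$\cI$ be the ideal of the universal subscheme $\cZ$. Since $\cI$ has rank 1, the trace splits
in every characteristic,
$$R\mathcal{H}om(\cI,\cI)=\oh\oplus N.$$
The complex $N$ is perfect, self-dual, and acyclic away from $\cZ$. As $\cZ$ is finite over $H$,
$$E=\big(R\pi_*N[1]\big)^\vee$$
is perfect and commutes with base change.

The fiber of $E^\vee$ at an ideal $I$ may be calculated on an affine
neighborhood of the subscheme. There, $\Hom(I,I)=\oh$ and $I$ has projective dimension at most 2.
So $E^\vee$ has amplitude $[0,1]$. By Serre duality, $E$ has rank 0.

The traceless part of the relative Atiyah class of $\cI$ lies in
$$H^1(H\times_S X,\ N\otimes \pi^*L_{H/S})=\Hom(E,L_{H/S}),$$
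where the equality is the projection formula. The resulting map
\begin{equation}
\label{obs}
E\rarr L_{H/S}
\end{equation}
is a perfect obstruction theory.

Indeed, by \cite[Theorem 4.5]{BF1}, the claim can be tested locally on square zero
extensions $B\subset \overline{B}$ of affine $S$-schemes, with ideal $J$ and a map $B\rarr H$.
We may replace $X$ by an affine neighborhood of the subscheme. Then
$$\Ext^i(E_B,J)=\Ext^{i+1}(\cI_B,\cI_B\otimes J), \qquad i=0,1,$$
and the Atiyah class governs the flat extensions $\overline{\cI}$ of the module $\cI_B$ by
\cite[IV.3.1]{Ill}. Away from the subscheme, $\overline{\cI}$ equals its determinant.
The identification extends across relative codimension 3 to a map
$\overline{\cI}\rarr \det\overline{\cI}$, which is injective on fibers and so has flat cokernel.
On an affine scheme, the trivialization of $\det \cI_B$ extends to $\det\overline{\cI}$.
Extensions of the module up to isomorphism are therefore the same as extensions of the subscheme.

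We obtain a virtual class,
$$[\Hilb^n(X/S)]^{vir}\in A_{\dim S}\big(\Hilb^n(X/S)\big).$$

\subsection{The product formula}

The direct sum
$$\mathsf{R}(X/S)=\bigoplus_{n\geq 0}A_*\big(\Sym^n(X/S)\big)$$
is a commutative ring. To multiply two classes, take the exterior product,
apply the refined Gysin map for the diagonal of $S$, and push forward by the addition of cycles.

For $j\geq 1$, let
$$\delta_j: A_*(X)\rarr A_*\big(\Sym^j(X/S)\big)$$
be the push-forward by $x\mapsto j[x]$. Let $K=\det T^\vee$. We write
$$\log M(-q)=\sum_{j\geq 1}m_j\, q^j, \qquad m_j=\frac{(-1)^j}{j}\sum_{e|j}e^2 .$$

\begin{tm}
\label{main}
For every field $k$ and every family $X\rarr S$ of relative dimension 3,
$$\sum_{n\geq 0} h_*[\Hilb^n(X/S)]^{vir}\ q^n=
\exp\Big(\sum_{j\geq 1} m_j\ \delta_j\big(c_3(T\otimes K)\big)\ q^j\Big)$$
in $\mathsf{R}(X/S)[[q]]$.
\end{tm}

Taking degrees when $S$ is a point yields the numerical formula.

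\begin{Corollary}
\label{one}
Formula \eqref{num} holds for every smooth, projective 3-fold over every field.
\end{Corollary}

The push-forward by $h$ loses no information about 0-cycles, see Lemma \ref{zero} below.

\begin{Corollary}
\label{two}
Let $X$ be a smooth, projective 3-fold over $k$. The virtual class is the unique element of
$A_0(\Hilb^n(X))$ with the push-forward given by Theorem \ref{main}. In particular, the
virtual classes vanish for all $n>0$ if and only if $c_3(T_X\otimes K_X)$ vanishes in $A_0(X)$.
\end{Corollary}

Rational Chow groups inject under algebraic field extension, and all our classes
are compatible with such extension. We assume from now on that $k$ is {\em algebraically closed}.

\subsection{An example}

Let $c=c_3(T\otimes K)=c_3-c_1c_2$. For $n=1$, the Hilbert scheme is $X$ with obstruction
bundle $\Lambda^2T=(T\otimes K)^\vee$. The virtual class is $-c$, in agreement with $m_1=-1$.
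For $n=2$, Theorem \ref{main} reads
$$h_*[\Hilb^2(X/S)]^{vir}=\frac12\,\delta_1(c)^2+\frac52\,\delta_2(c).$$

\section{Natural sheaves}

\subsection{Summary}

Fix a relative dimension $d\geq 1$. A {\em morphism} of families,
$$f:X'/S'\rarr X/S,$$
is a commutative square for which $X'\rarr X\times_S S'$ is \'etale. Let
$$(X')^n_f\subset (X')^n$$
be the locus of tuples whose distinct entries have distinct images. The locus is
open since the diagonal of a separated \'etale map is open and closed. Let
$$f^n:(X')^n_f\rarr X^n$$
be the induced map.

A {\em natural sheaf} $F$ in $n$ variables consists of a coherent sheaf $F_X$ on $X^n$ for every family,
and an isomorphism
\begin{equation}
\label{nat}
(f^n)^*F_X\rarr F_{X'}|_{(X')^n_f}
\end{equation}
for every morphism, compatible with identities and composition.
Maps of natural sheaves are required to commute with \eqref{nat}. We will see
the resulting category $\Nat_n$ is abelian.

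There are two basic constructions. First, a finite dimensional algebraic representation $V$ of $\GL_d^m$
determines a {\em tensor bundle} $V(T)\in \Nat_m$, associated to the tangent bundles of the $m$ factors.
Second, a set partition $P$ of $\{1,\ldots,n\}$ with $m$ blocks determines a diagonal,
$$\Delta_P:X^m\rarr X^n.$$
The scheme theoretic inverse image of $\Delta_P$ under $f^n$ is the corresponding diagonal of $(X')^n_f$.
So the ideal $I_P$ of the diagonal is natural, and $\Delta_{P*}$ identifies $\Nat_m$ with the category of
natural sheaves annihilated by $I_P$.

\begin{tm}
\label{gen}
The Grothendieck group of $\Nat_n$ is generated by the sheaves $\Delta_{P*}V(T)$.
\end{tm}

\subsection{Charts}
\label{charts}

A {\em chart} is a morphism
$$g:U/S\rarr \A^d/\Spec k$$
defined on an open set $U\subset X$. The map $g^n$ is smooth.

Every closed point of $X^n$ lies in $U^n_g$ for some chart. Indeed, the entries
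lie in an affine open set, on which we can find $d$ functions with prescribed
values and relative differentials at the entries.

Let $f:X'/S'\rarr X/S$ be a morphism and let $x\in (X')^n_f$. If $g$ is a chart at $f^n(x)$, then
$gf$ is a chart at $x$. Although $f^n$ need not be flat, both $g^n$ and $(gf)^n$ are. We draw three conclusions.
\begin{enumerate}
\item[(i)] Given maps \eqref{nat} compatible with composition, all are isomorphisms
as soon as those for open immersions and charts are.
\item[(ii)] A system of coherent subsheaves of a natural sheaf is natural as soon as it is compatible with open immersions and charts.
Hence kernels, images, and cokernels are natural. The category $\Nat_n$ is abelian, and $F\mapsto F_X$ is exact.
\item[(iii)] A natural sheaf is supported on a given union of diagonals for all families if it is so for $\A^d$.
\end{enumerate}

\subsection{Distinct points}

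Let $j:B\rarr X^m$ be the open set of tuples with distinct entries.
Call a natural sheaf {\em degenerate} if it vanishes on $B$ for every family.

\begin{lm}
\label{rees}
Let $G\in\Nat_m$. There are finitely many representations $V_a$ of $\GL_d^m$ and, for every family, a finite filtration
of $G_X|_B$ by subbundles $G^a_B$ with isomorphisms
$$G^a_B/G^{a+1}_B\cong V_a(T)|_B.$$
The filtrations and the isomorphisms are compatible with morphisms of families.
\end{lm}

\bpf
Consider any family $Y\rarr R$ with disjoint sections $y=(y_1,\ldots,y_m)$, and let
$$G(Y,y)=y^*G_Y.$$
By naturality, $G(Y,y)$ is compatible with morphisms of families which respect the sections.
Locally on $R$, there is a chart sending the sections to $m$ distinct {\em constant} points
of $\A^d$. Hence $G(Y,y)$ is a vector bundle on $R$.

Let $V$ be the value of $G$ on the disjoint union of $m$ copies of $\A^d$, marked at the origins.
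Naturality for families over $\GL_d^m$ makes $V$ an algebraic representation. Let
$$V=\bigoplus_a V_a$$
be the decomposition into weight spaces for the scalars $\Gm\subset \GL_d^m$. The $V_a$ are subrepresentations.
Let $Y$ be the disjoint union of vector bundles $W_1,\ldots,W_m$ of rank $d$ on $R$, marked by the zero sections.
After trivializing the bundles locally and applying naturality to the transition functions,
we find a canonical isomorphism
\begin{equation}
\label{lin}
G(Y,y)\cong V(W_1,\ldots,W_m).
\end{equation}

The family $X_B=X\times_S B$ has $m$ tautological disjoint sections $x$, and
$$G(X_B,x)=G_X|_B.$$
Let $\Sigma\subset X_B$ be the union of the sections, and let
$$D\rarr B\times \A^1$$
be the deformation to the normal bundle of $\Sigma$. Then $D$ is a family with $m$ disjoint sections $y$.
Over $1\in\A^1$, we recover $(X_B,x)$. Over $0$, we have the disjoint union of the $m$
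tangent bundles with their zero sections.

The group $\Gm$ acts on $(D,y)$, covering the scaling of $\A^1$, and acts on the tangent
bundles over $0$ by scalars. By naturality for the action map,
$$\cG=G(D,y)$$
is a $\Gm$-equivariant vector bundle on $B\times\A^1$. Such a bundle is the Rees bundle of
a canonical filtration of $\cG|_{1}$ by subbundles, whose graded pieces are the weight summands of $\cG|_0$.
By \eqref{lin}, the summands are the bundles $V_a(T)|_B$, suitably indexed.

Finally, let $f:X'/S'\rarr X/S$ be a morphism, and let $B'_f=B'\cap (X')^m_f$. Over $B'_f$,
the inverse image of $\Sigma$ is the disjoint union of $\Sigma'$ and another closed subscheme.
Removing the latter from $X'\times_{S'}B'_f$ does not change $\cG'$. After the removal, $f$ induces
a $\Gm$-equivariant morphism $D'\rarr D$ of families respecting the sections, given over $0$
by the differential of $f$. The compatibility follows.
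\epf

\begin{lm}
\label{ext}
In the Grothendieck group of $\Nat_m$, every natural sheaf is the sum of a tensor bundle
and an integral combination of degenerate sheaves.
\end{lm}

\bpf
We extend the filtration of Lemma \ref{rees} across the diagonals by
$$G^a=\ker\Big(G_X\rarr j_*\big(G_X|_B\,/\,G^a_B\big)\Big).$$
A quasi-coherent subsheaf of a coherent sheaf is coherent. Since $j_*$ commutes with
flat base change, $G^a$ is natural by (ii). We have $G^a=G$ for $a\ll 0$, and $G^a$ is degenerate for $a\gg 0$.

Let $Q=G^a/G^{a+1}$. The isomorphism of Lemma \ref{rees} on $B$ need not extend to $X^m$, but its graph does:
$$\Gamma=\ker\Big(Q\oplus V_a(T)\rarr j_*\big(V_a(T)|_B\big)\Big),$$
where the arrow is the difference of the two restrictions. Again, $\Gamma$ is coherent and natural.
The projections of $\Gamma$ to $Q$ and to $V_a(T)$ are isomorphisms on $B$, so their
kernels and cokernels are degenerate. Hence $[Q]-[V_a(T)]$ is a combination of degenerate sheaves.
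We sum over $a$.
\epf

\subsection{Proof of Theorem \ref{gen}}

Let $\mathcal P$ be a set of partitions of $\{1,\ldots,n\}$ closed under merging blocks, and let
$$Z_{\mathcal P}\subset X^n$$
be the union of the corresponding diagonals. We prove the result for natural sheaves $F$ supported on
$Z_{\mathcal P}$ by induction on the size of $\mathcal P$. If $\mathcal P$ is empty, then $F=0$.

Let $P\in\mathcal P$ have the largest number $m$ of blocks, and let $\mathcal P'=\mathcal P\setminus\{P\}$.
Then $\mathcal P'$ is closed under merging, and
$$Z_{\mathcal P}\setminus Z_{\mathcal P'}=\Delta_P(B).$$
For $X=\A^d$, the sheaf $I_P^rF$ is supported on $Z_{\mathcal P'}$ for some $r$. By (iii), the same $r$
serves for all families.

The quotients $I_P^iF/I_P^{i+1}F$, for $0\leq i<r$, have the form $\Delta_{P*}G$ with $G\in\Nat_m$.
We apply Lemma \ref{ext} to each $G$. The push-forward of a degenerate sheaf by $\Delta_P$ is
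supported on $Z_{\mathcal P'}$, and the induction is complete.
\epf

\section{The cycle formula}

\subsection{Summary}

Let $d=3$. Introduce a variable $y_{j,\gamma}$ of weight $j$ for every $j\geq 1$ and every
monomial $\gamma$ in $c_1,c_2,c_3$. A polynomial in these variables is evaluated in
$\mathsf{R}(X/S)$ by the substitution
$$y_{j,\gamma}\mapsto \delta_j\big(\gamma(T)\big).$$
We first show $h_*[\Hilb^n(X/S)]^{vir}$ is the value of a polynomial which depends
only on $n$ and $k$. We then identify the polynomial by localization on disjoint unions of affine spaces.

\subsection{\'Etale maps}

Let $f:X'/S'\rarr X/S$ be a morphism of families. A subscript $f$ will
denote the open set where $f$ is injective on the support.

\begin{lm}
\label{et}
The map $H'_f\rarr H\times_S S'$ is \'etale, and both squares of
$$
\begin{CD}
H'_f @>>> \Sym^n(X'/S')_f @<<< (X')^n_f\\
@VVV @VVV @VVV\\
H @>>> \Sym^n(X/S) @<<< X^n
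\end{CD}
$$
are cartesian. The pull-back of $E$ to $H'_f$ is canonically isomorphic to $E'$,
compatibly with composition and with the maps \eqref{obs}.
\end{lm}

\bpf
All the assertions hold for base changes, so we may assume $S'=S$.
The map $f^n$ is then \'etale and $S_n$-equivariant, and preserves the stabilizers of geometric points.
Hence the map of quotients is \'etale and the right square is cartesian, see \cite[V.2]{SGA}.

If $f$ is injective on the support of a finite subscheme of $X'$, the subscheme maps isomorphically to its image.
Deformations of the image lift uniquely. So $H'_f\rarr H$ is \'etale. The map from $H'_f$ to
the fiber product in the left square is \'etale and bijective on geometric points, hence is an isomorphism.

The inverse image of $\cZ$ in $H'_f\times_S X'$ contains $\cZ'$ as an open and closed subscheme.
On a neighborhood of $\cZ'$, therefore, $\cI$, $N$, and the Atiyah class pull back to their primed versions.
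The neighborhood is \'etale over $H'_f\times_S X$, and $\cZ'$ maps isomorphically to
the universal subscheme there. By excision, the direct images on $H'_f$ of complexes supported on
these subschemes agree. The last assertion follows.
\epf

For a partition $\lambda$ of $n$, let $d_\lambda>0$ be the length of a geometric fiber of $\sigma$
over a cycle with multiplicities $\lambda$. By the right square, the length can be calculated
on a disjoint union of affine spaces at the origins. It depends only on $\lambda$ and $k$.
Since $\sigma$ is not flat, $d_\lambda$ need not equal $n!$.

\subsection{The cone}

\begin{lm}
\label{univ}
There is a polynomial $\Phi_n\in\Q[y_{j,\gamma}]$ of weight $n$, depending only on $n$ and $k$, whose
value for every family is $h_*[\Hilb^n(X/S)]^{vir}$.
\end{lm}

\bpf
The obstruction theory embeds the relative intrinsic normal cone of $H$ in a vector bundle stack,
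$$\fC\subset \fE=h^1/h^0(E^\vee).$$
The intrinsic normal cone commutes with \'etale maps and flat base change \cite{BF1}. By Lemma \ref{et},
the embedding is pulled back, along every chart, from the embedding for $\Hilb^n(\A^3)$.

Let $\fC_{\mu,\lambda}$ be the reduced union of those components of $\fC$ which have multiplicity $\mu$
and whose generic points lie over cycles with multiplicities $\lambda$. Then
$$[\fC]=\sum_{\mu,\lambda}\mu\,[\fC_{\mu,\lambda}].$$
Charts induce smooth maps of Hilbert schemes, so the substacks $\fC_{\mu,\lambda}$ are also
pulled back along charts. As in Section \ref{charts}, they are then compatible with all
morphisms of families. Only the finitely many pairs $(\mu,\lambda)$ which occur for $\A^3$ are needed.

We now order the points. Let
$$\widetilde H=H\times_{\Sym^n(X/S)}X^n,$$
with projections $\nu:\widetilde H\rarr H$ and $\rho:\widetilde H\rarr X^n$. The map $\nu$ is finite and
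$\rho$ is projective. Let $\widetilde{\fC}_{\mu,\lambda}\subset\widetilde{\fE}$ be the pull-back of
$\fC_{\mu,\lambda}\subset\fE$ by $\nu$. Define
$$\cT_i=L_i0^*\,\oh_{\widetilde{\fC}_{\mu,\lambda}},$$
where $0:\widetilde H\rarr\widetilde{\fE}$ is the zero section.

Since $H$ is quasi-projective, $E^\vee$ is represented by vector bundles $E_0\rarr E_1$, both of some rank $r$.
The substack $\fC_{\mu,\lambda}$ corresponds to a reduced subscheme $C\subset E_1$ of pure dimension
$r+\dim S$. If $\widetilde C\subset\nu^*E_1$ is the pull-back, then
$$\cT_i=\mathcal{T}or_i^{\,\oh_{\nu^*E_1}}(\oh_{\widetilde C},\oh_{\widetilde H}).$$
So the $\cT_i$ are coherent and commute with flat base change. By the charts, they vanish for $i$ beyond
a bound independent of the family.

We claim the sheaves
$$R^l\rho_*\cT_i$$
are natural. By Lemma \ref{et}, $\widetilde H$, $\widetilde{\fE}$, and $\widetilde{\fC}_{\mu,\lambda}$
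commute with pull-back by $f^n$. The identification of the vector bundle stacks is canonical up to
2-isomorphisms induced by chain homotopies. These are trivial on the zero section and do not affect the maps on $\cT_i$.
We obtain base change maps \eqref{nat} compatible with composition. They are isomorphisms when $f^n$ is flat,
hence always by (i). Let
$$F_{\mu,\lambda}=\sum_{i,l}(-1)^{i+l}\,[R^l\rho_*\cT_i]\ \in K_0(\Nat_n).$$

Let $\tau$ be the Riemann-Roch transformation of \cite[Theorem 18.3]{Ful}. It commutes with proper push-forward,
commutes with pull-back by regular embeddings up to the Todd class of the normal bundle, and sends a structure
sheaf to its top dimensional cycle plus lower terms. Therefore
$$\tau\Big(\sum_i(-1)^i[\cT_i]\Big)=0^![\widetilde C]_{r+\dim S}+\ldots,$$
where the omitted terms have dimension less than $\dim S$. The finite map $\widetilde C\rarr C$ has fibers of length $d_\lambda$
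at all generic points of the reduced scheme $C$. So $[\widetilde C]_{r+\dim S}$ pushes forward to $d_\lambda[C]$.
Using $h\nu=\sigma\rho$, we conclude
\begin{equation}
\label{cone}
h_*[H]^{vir}=\sum_{\mu,\lambda}\frac{\mu}{d_\lambda}\
\sigma_*\Big\{\ch(F_{\mu,\lambda})\,\td(T_{X^n/S})\cap[X^n]\Big\}_{\dim S}\ .
\end{equation}
We have dropped the factor $\td(T_S)$, which is harmless since $\tau(F_{\mu,\lambda})$ has no terms of dimension
greater than $\dim S$.

By Theorem \ref{gen}, each $F_{\mu,\lambda}$ is a fixed integral combination of sheaves $\Delta_{P*}V(T)$.
By Grothendieck-Riemann-Roch,
$$\ch\big(\Delta_{P*}V(T)\big)\,\td(T_{X^n/S})=\Delta_{P*}\Big(\ch\big(V(T)\big)\,\td(T_{X^m/S})\Big).$$
The part of dimension $\dim S$ is the push-forward of a fixed rational combination of
products $\gamma_1\times_S\cdots\times_S\gamma_m$ of Chern monomials of total degree $3m$.
If the blocks of $P$ have sizes $j_1,\ldots,j_m$, then
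$$\sigma_*\Delta_{P*}(\gamma_1\times_S\cdots\times_S\gamma_m)=\delta_{j_1}(\gamma_1)\cdots\delta_{j_m}(\gamma_m).$$
Substitution in \eqref{cone} yields $\Phi_n$.
\epf

\subsection{Localization}
\label{loc}

The cone, the lengths $d_\lambda$, and the representations in Theorem \ref{gen} may all depend on the characteristic.
The equivariant series of $\A^3$ does not.

Let $\Gm^3$ act on $\A^3$ with tangent weights $s=(s_1,s_2,s_3)$. For a Chern polynomial $\gamma$, let
$$\langle\gamma\rangle(s)=\frac{\gamma(s)}{s_1s_2s_3},$$
where $c_i(s)$ is the $i^{th}$ elementary symmetric function. For $c=c_3-c_1c_2$, we have
$$\langle c\rangle(s)=-\frac{(s_1+s_2)(s_1+s_3)(s_2+s_3)}{s_1s_2s_3}.$$

We use the virtual localization formula \cite{GP}, which holds over any field \cite{AKLPR}:
after inverting the equivariant parameters, the virtual class is the push-forward of the virtual class of the
fixed locus divided by the Euler class of the virtual normal bundle.

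\begin{lm}
\label{vert}
Over every field, the generating series of the fixed point contributions to the
classes $[\Hilb^n(\A^3)]^{vir}$ is $M(-q)^{\langle c\rangle(s)}$.
\end{lm}

\bpf
The fixed points are the monomial ideals $I$ of finite colength. No torus weight occurs in both $I$ and $\oh/I$,
so the tangent space $\Hom(I,\oh/I)$ has no fixed part. The fixed points are reduced and isolated.

The character of the virtual tangent space,
$$\chi(\oh,\oh)-\chi(I,I),$$
is determined by the multigraded Hilbert series of $I$ and so is independent of the field. Over $\com$, the character has no
constant term \cite{MNOP1}. Hence, over $k$, the obstruction space has no fixed part, and the
contribution of $I$ is the same rational function of $s$ as over $\com$.
The sum of the complex contributions is $M(-q)^{\langle c\rangle(s)}$ by \cite[Theorem 1]{MNOP2}.
\epf

\subsection{Proof of Theorem \ref{main}}

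Define polynomials $\Psi_n$ of weight $n$ by
$$\sum_{n\geq 0}\Psi_n\, q^n=\exp\Big(\sum_{j\geq 1}m_j\,(y_{j,c_3}-y_{j,c_1c_2})\,q^j\Big).$$
By Lemma \ref{univ}, it is enough to prove $\Phi_n=\Psi_n$.

Let $Y$ be the disjoint union of $r$ copies of $\A^3$. Let the torus $\T=(\Gm^3)^r$ act with
independent weights $s^a=(s^a_1,s^a_2,s^a_3)$ on the copies. Equivariant Chow groups are
calculated on the approximations of the Borel construction \cite{EG1}. For $Y$, the approximations are families
over products of projective spaces. So Lemma \ref{univ} holds in the ring
$$\bigoplus_{n\geq 0}A^{\T}_*(\Sym^nY).$$

The fixed points of the symmetric products are the cycles $\sum_a n_a[0_a]$ supported at the origins. By the
localization theorem \cite{EG2}, they form a basis after extending scalars to $\Q(s^1,\ldots,s^r)$.
Sending the fixed point $\sum_a n_a[0_a]$ to $\prod_a q_a^{n_a}$ defines a ring homomorphism
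to $\Q(s^1,\ldots,s^r)[q_1,\ldots,q_r]$, under which
\begin{equation}
\label{sub}
\delta_j(\gamma)\mapsto\sum_{a=1}^r q_a^j\,\langle\gamma\rangle(s^a).
\end{equation}

The Hilbert scheme of $Y$ is a union of products of Hilbert schemes of the components, with the product obstruction theories.
By Lemma \ref{vert}, the image of $h_*[\Hilb^n(Y)]^{vir}$ is the part of degree $n$ in the $q_a$ of
$$\prod_{a=1}^r M(-q_a)^{\langle c\rangle(s^a)}.$$
The image of $\Psi_n$ is the same. Hence $\Phi_n-\Psi_n$ vanishes under the substitution \eqref{sub}, for every $r$.

Let $y_{j_1,\gamma_1},\ldots,y_{j_e,\gamma_e}$ be the variables which occur in $\Phi_n-\Psi_n$.
The functions $q^{j_i}\langle\gamma_i\rangle(s)$ are linearly independent. So the vectors
$$v(q,s)=\Big(q^{j_1}\langle\gamma_1\rangle(s),\ \ldots,\ q^{j_e}\langle\gamma_e\rangle(s)\Big),
\qquad q,s_1,s_2,s_3\in\Q^*,$$
span $\Q^e$. We have shown $\Phi_n-\Psi_n$ vanishes on every finite sum of such vectors. The sums
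include all positive integral combinations of a basis and are Zariski dense. Therefore $\Phi_n=\Psi_n$.
\epf

\subsection{Zero cycles on the Hilbert scheme}

Corollary \ref{two} follows from Theorem \ref{main} and the next result, a standard
argument included for completeness.

\begin{lm}
\label{zero}
Let $X$ be a nonsingular, projective variety. Then
$$h_*:A_0(\Hilb^n(X))\rarr A_0(\Sym^n(X))$$
is an isomorphism.
\end{lm}

\bpf
A reduced fiber of $h$ over a closed point is a product of reduced punctual Hilbert schemes. It is projective and connected \cite{Fog}.
After a choice of formal coordinates, it carries a $\Gm$-action with finitely many fixed points.

Any two closed points of the fiber lie on a connected curve. The limit of the curve under
$\Gm$ is connected and invariant, so its components are orbit closures and are rational. The two points are joined
to the limit by their own orbit closures. Hence all closed points of a fiber are rationally equivalent.

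Lifting closed points arbitrarily therefore defines a homomorphism $u$ from the 0-cycles on $\Sym^n(X)$ to $A_0(\Hilb^n(X))$, and
$$u(h_*z)=[z]$$
for every 0-cycle $z$. We must show $u$ respects rational equivalence.
Let $\phi$ be a nonzero rational function on an integral curve $C\subset\Sym^n(X)$.
Since $h$ is projective and surjective, there is an integral curve $C'$ in the Hilbert scheme mapping onto $C$
with some degree $b>0$. Then
$$b\cdot u(\operatorname{div}_C\phi)=u(h_*\operatorname{div}_{C'}\phi)=[\operatorname{div}_{C'}\phi]=0.$$
So $u$ descends to an inverse of $h_*$.
\epf

\subsection{Curve classes and torsion}

Our results are limited to points. Natural sheaves can be analyzed because every finite subset of
a 3-fold lies in a chart, and a complete curve does not. We prove nothing here about the rationality of the
Donaldson-Thomas series of a non-liftable 3-fold in nonzero curve classes.
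The denominators in \eqref{cone} also leave the virtual class undetermined up to torsion in the integral Chow group.

\begin{thebibliography}{99}

\bibitem{AKLPR} D.~Aranha, A.~Khan, A.~Latyntsev, H.~Park, and C.~Ravi,
{\em Virtual localization revisited}, arXiv:2207.01652.

\bibitem{BF1} K.~Behrend and B.~Fantechi, {\em The intrinsic normal cone},
Invent. Math. {\bf 128} (1997), 45--88.

\bibitem{BF2} K.~Behrend and B.~Fantechi, {\em Symmetric obstruction theories and Hilbert schemes of points
on threefolds}, Algebra Number Theory {\bf 2} (2008), 313--345.

\bibitem{EG1} D.~Edidin and W.~Graham, {\em Equivariant intersection theory},
Invent. Math. {\bf 131} (1998), 595--634.

\bibitem{EG2} D.~Edidin and W.~Graham, {\em Localization in equivariant intersection theory and the
Bott residue formula}, Amer. J. Math. {\bf 120} (1998), 619--636.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche, and M.~Lehn, {\em On the cobordism class of the Hilbert scheme
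of a surface}, J. Algebraic Geom. {\bf 10} (2001), 81--100.

\bibitem{Fog} J.~Fogarty, {\em Algebraic families on an algebraic surface},
Amer. J. Math. {\bf 90} (1968), 511--521.

\bibitem{Ful} W.~Fulton, {\em Intersection theory}, second edition, Springer, 1998.

\bibitem{GP} T.~Graber and R.~Pandharipande, {\em Localization of virtual classes},
Invent. Math. {\bf 135} (1999), 487--518.

\bibitem{SGA} A.~Grothendieck, {\em Rev\^etements \'etales et groupe fondamental},
Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem{Hir} M.~Hirokado, {\em A non-liftable Calabi-Yau threefold in characteristic 3},
Tohoku Math. J. {\bf 51} (1999), 479--487.

\bibitem{HT} D.~Huybrechts and R.~Thomas, {\em Deformation-obstruction theory for complexes via Atiyah and
Kodaira-Spencer classes}, Math. Ann. {\bf 346} (2010), 545--569.

\bibitem{Ill} L.~Illusie, {\em Complexe cotangent et d\'eformations I},
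Lecture Notes in Math. {\bf 239}, Springer, 1971.

\bibitem{Iv} B.~Iversen, {\em Linear determinants with applications to the Picard scheme of a family of
algebraic curves}, Lecture Notes in Math. {\bf 174}, Springer, 1970.

\bibitem{LP} M.~Levine and R.~Pandharipande, {\em Algebraic cobordism revisited},
Invent. Math. {\bf 176} (2009), 63--130.

\bibitem{Li} J.~Li, {\em Zero dimensional Donaldson-Thomas invariants of threefolds},
Geom. Topol. {\bf 10} (2006), 2117--2171.

\bibitem{MNOP1} D.~Maulik, N.~Nekrasov, A.~Okounkov, and R.~Pandharipande,
{\em Gromov-Witten theory and Donaldson-Thomas theory, I}, Compos. Math. {\bf 142} (2006), 1263--1285.

\bibitem{MNOP2} D.~Maulik, N.~Nekrasov, A.~Okounkov, and R.~Pandharipande,
{\em Gromov-Witten theory and Donaldson-Thomas theory, II}, Compos. Math. {\bf 142} (2006), 1286--1304.

\bibitem{Nes} D.~Nesterov, {\em Hilbert schemes of points and Fulton-MacPherson compactifications},
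preprint, 2025.

\bibitem{Ok} A.~Okounkov, {\em Lectures on K-theoretic computations in enumerative geometry},
arXiv:1512.07363.

\bibitem{PT} R.~Palais and C.-L.~Terng, {\em Natural bundles have finite order},
Topology {\bf 16} (1977), 271--277.

\bibitem{Ren} J.~Rennemo, {\em Universal polynomials for tautological integrals on Hilbert schemes},
Geom. Topol. {\bf 21} (2017), 253--314.

\bibitem{Rep} {\em Algebraic cobordism and the Lazard ring}, in
Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem{Serre} J.-P.~Serre, {\em Exemples de vari\'et\'es projectives en caract\'eristique $p$ non relevables en
caract\'eristique z\'ero}, Proc. Nat. Acad. Sci. U.S.A. {\bf 47} (1961), 108--109.

\bibitem{Thom} R.~Thomas, {\em A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on
$K3$ fibrations}, J. Differential Geom. {\bf 54} (2000), 367--438.

\end{thebibliography}

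\end{document}
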